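\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Op}{Op}
\newcommand{\Uqg}{\mathcal{U}_{q}(\mathfrak{g})}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\slh}{\widehat{\mathfrak{sl}}_{2}}

\numberwithin{equation}{section}
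\title{Spectra of standard modules of quantum affine algebras\\ and completeness of the Bethe ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every untwisted quantum affine algebra and every regular twist, we determine which joint eigenvalues of the transfer matrices occur in finite-dimensional representations. They are in bijection with the monomials for which an explicit $q$-difference equation has a rational solution. This establishes the $q$-Langlands correspondence between spectra and $q$-opers, and is a converse to a theorem of Frenkel and Hernandez. We also prove that the Bethe ansatz is complete in all types. On a long enough generic standard module, the spectrum in a given depth is simple and is parametrized by the admissible solutions of the Bethe equations. On a module with a single dominant monomial, the whole spectrum is obtained, with its multiplicities, from limits of such solutions.
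\end{abstract}

\tableofcontents

\section*{Introduction}

Quantum affine algebras come from the theory of solvable lattice models. Let $\Uqg$ be an untwisted quantum affine algebra, with $q$ not a root of unity. Each finite-dimensional module $V$ defines a \textit{transfer matrix} $t_V(z,u)$, which depends on a \textit{twist} $u$ in a maximal torus. The transfer matrices commute, and they act on every finite-dimensional module $W$. For $\mathfrak g=\slh$ and $W$ a tensor product of two-dimensional modules, they are the conserved quantities of the XXZ chain. The basic problem of the subject, which goes back to Bethe \cite{Be}, is to find their joint eigenvalues.

When the twist tends to zero, the transfer matrices degenerate to the $\ell$-Cartan subalgebra, and their spectrum is the $q$-character of Frenkel and Reshetikhin \cite{FR}. Much is known in this limit. Nakajima \cite{N1,N2} computed the $q$-characters of simple modules in simply-laced types from those of the \textit{standard modules}, which are the tensor products of fundamental modules; see \cite{FQ,VV,HN} for recent extensions. Bittmann \cite{Bi} studied standard modules to which more and more factors are added, with the aim of finding standard objects for the category $\cO$ of Hernandez and Jimbo \cite{HJ}.

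For a non-zero twist, the main tool is this category $\cO$. Using it, Frenkel and Hernandez \cite{FH1} proved that for a generic twist each eigenvalue of $t_V(z,u)$ is obtained by substituting ratios of certain polynomials $Q_i(z)$ into the $q$-character of $V$. Feigin, Jimbo, Miwa and Mukhin \cite{FJMM} proved that the roots of these polynomials satisfy the Bethe equations; see also \cite{FH2}. These are necessary conditions. The Bethe equations have many singular solutions, and deciding which solutions occur is the problem of \textit{completeness} of the Bethe ansatz.

Completeness theorems are known in type $A$, for the present models or for their rational limits \cite{TV,MTV,MN,CLV}. For the Gaudin model, which is a further limit, the spectrum is known in all types: it is a set of opers without monodromy \cite{FFR,Ry}. An analogous description for quantum affine algebras, the $q$-Langlands correspondence, was proposed by Frenkel, Koroteev, Sage and Zeitlin \cite{FKSZ}; see also \cite{ESV}. They relate non-degenerate solutions of the Bethe equations to $q$-opers, and the passage from there to the spectrum depends on completeness. In non-simply-laced types their $q$-opers describe a different model \cite{FHR}.

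Here we prove the correspondence in all untwisted types, with no non-degeneracy assumption. To a Laurent monomial $m$ in the variables $Y_{i,a}$ we attach a candidate eigenvalue $e(u,m)$ and a $q$-difference equation. We call $m$ \textit{monodromy-free} if this equation has a rational solution. Such a monomial has a \textit{type}, which is a dominant monomial, and we write $\Op_u(P)$ for the set of those of type $P$. Suppose that $u$ satisfies an explicit non-resonance condition. We show (Theorem \ref{theomain}) that $m\mapsto e(u,m)$ is a bijection from the monodromy-free monomials onto the joint eigenvalues which occur in finite-dimensional modules. Under this bijection, the spectra of the simple module $L(P)$ and of the standard module $M(P)$ satisfy
\begin{equation*}
\Op_u(P)\ \subset\ \Sp_u L(P)\ \subset\ \Sp_u M(P)\ \subset\ \bigsqcup_{P'\leq P}\Op_u(P').
\end{equation*}
The last inclusion is an equality for every standard module in simply-laced types. In all types, the three inclusions are equalities for generic standard modules and for homogeneous chains of fundamental modules (Corollary \ref{corstandard}).

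We also obtain completeness in its classical form (Theorem \ref{theocomplete}). Consider a generic standard module with at least $2\beta_i$ factors of each colour $i$, and a generic twist. Then the Bethe equations with $\beta_i$ roots of colour $i$ have exactly as many admissible solutions as the dimension of the corresponding weight space, and these solutions give the spectrum, which is simple. On a module with a single dominant monomial, such as a tensor power of a Kirillov--Reshetikhin module, limits of admissible solutions give the spectrum with its multiplicities in every weight space (Corollary \ref{cormult}).

As in \cite{Bi}, we study a standard module by adding many factors to it. We let their spectral parameters vary freely, and send them to infinity only at the end. The main point is that the variety of all eigenvalues then becomes irreducible (Theorem \ref{theoirr}). To prove this, we move Bethe roots from one tensor factor to another along rank one degenerations of the twist, until each factor carries at most one root.

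Several ingredients are adapted from earlier work. Degenerating the twist in order to count solutions is a method of \cite{TV}, and our reduction to rank one is modelled on \cite{FM}. Moving a Miura oper in a flag variety to make it generic is an idea of \cite{Fr,MV}. Identity (\ref{Psisys}) is a form of the $\Psi$-system of \cite{DDMST,MRV}. The unfolding of the Dynkin diagram is that of \cite{FO,VV}, and chains of flags like ours are related to the category $\cO$ in \cite{KLLPW}.

Section \ref{sectback} fixes the notation and recalls what we need on transfer matrices. In Section \ref{sectop} we define monodromy-free monomials, state the main theorem, and compare these monomials with limits of solutions of the Bethe equations. Section \ref{sectspec} proves the irreducibility theorem. In Section \ref{sectdecomp} we deduce the main theorem and the completeness results.

\section{Background}\label{sectback}

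\subsection{Finite-dimensional representations}

Let $\mathfrak g$ be an untwisted affine Kac--Moody algebra and $\dot{\mathfrak g}$ the underlying simple Lie algebra. We denote its Cartan matrix by $(C_{ij})_{i,j\in I}$, its simple roots by $\alpha_i$, its fundamental weights by $\omega_i$, its weight lattice by $\Lambda$ and its Weyl group by $\mathcal W$. Put $b_{ij}=(\alpha_i,\alpha_j)=d_iC_{ij}$, where the $d_i$ are coprime positive integers. We write $i\sim j$ if $C_{ij}<0$, and then set
\begin{equation*}
K_{ij}=\{C_{ij}+1,\,C_{ij}+3,\ldots,\,-C_{ij}-1\}.
\end{equation*}
Fix $q\in\C^\times$, not a root of unity, together with a logarithm, and let $q_i=q^{d_i}$. An \textit{orbit} is a coset $aq^{\Z}\subset\C^\times$. A property holds for \textit{very general} points of a variety if it holds outside a countable union of proper subvarieties. All $\Uqg$-modules are finite-dimensional and of type 1.

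To a Laurent monomial $m=\prod Y_{i,a}^{m_{i,a}}$ we attach its weight $\wt m=\sum m_{i,a}\omega_i$ and the rational functions
\begin{equation*}
m_i(z)=\prod_{a}(1-z/a)^{m_{i,a}}\qquad(i\in I).
\end{equation*}
The monomial is \textit{$i$-dominant} if $m_i$ is a polynomial, and \textit{dominant} if this holds for all $i$. Let
\begin{equation*}
A_{j,a}=Y_{j,aq_j^{-1}}Y_{j,aq_j}\prod_{i\sim j}\prod_{k\in K_{ij}}Y_{i,aq^k}^{-1}.
\end{equation*}
For a tuple $Q=(Q_i)_{i\in I}$ of polynomials with constant term 1, put $A_Q=\prod_i\prod_{Q_i(x)=0}A_{i,x}$, the roots being counted with multiplicity, and $\deg Q=\sum_i(\deg Q_i)\alpha_i$. The roots of $Q_i$ are the roots of $Q$ of \textit{colour} $i$. We write $m\leq P$ if $m=PA_Q^{-1}$ for some $Q$. This $Q$ is unique, and
\begin{equation}\label{mi}
m_i(z)=P_i(z)\,\frac{\prod_{j\sim i}\prod_{k\in K_{ij}}Q_j(zq^k)}{Q_i(zq_i^{-1})\,Q_i(zq_i)}.
\end{equation}

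For $P$ dominant, $L(P)$ is the simple module with highest monomial $P$. The \textit{standard module} $M(P)$ is the tensor product of the fundamental modules $V_{i,a}=L(Y_{i,a})$ corresponding to the factors of $P$. Only its class in the Grothendieck ring will matter, so we do not specify the order of the factors. In both modules, the weight space of \textit{depth} $\beta$ is that of weight $\wt P-\beta$. A module is \textit{special} if its $q$-character contains a single dominant monomial, counted with multiplicity. We use the following facts \cite{FR,FM}.

\begin{enumerate}[(F1)]
\item The $q$-character $\chi_q$ is an injective morphism on the Grothendieck ring, and this ring is generated by the fundamental modules. For each $i$, the image of $\chi_q$ lies in $\Z[Y_{j,a}^{\pm1},\,Y_{i,a}(1+A_{i,aq_i}^{-1})]_{j\neq i,\,a\in\C^\times}$.
\item The monomials of $L(P)$ have the form $PA_Q^{-1}$, where each root of $Q$ is in the orbit of a root of $P$.
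\item The module $V_{i,a}$ is special. The monomial $Y_{i,a}A_{i,aq_i}^{-1}$ has multiplicity one in it. For every other monomial $Y_{i,a}A_Q^{-1}\neq Y_{i,a}$, the tuple $Q$ has a root of colour $i$ and a root of another colour. The lowest monomial has the form $Y_{j,b}^{-1}$, and it is $\leq$ all the others.
\item If $Q$ has a root in a given orbit, then $A_Q^{-1}$ has negative exponents at two different points of this orbit, namely the two extreme points which occur in it.
\end{enumerate}

\subsection{Transfer matrices}

We follow the conventions of \cite{FH1}. The universal $R$-matrix factors as $\cR=\cR^+\cR^0\cR^-\cR^\infty$ \cite{Da}. The factor $\cR^\infty$ acts on $V_\lambda\otimes W_\mu$ by $q^{-(\lambda,\mu)}$. The factor $\cR^+$ (resp.\ $\cR^-$) is an ordered product of $q$-exponentials of multiples of tensors of root vectors $E_\gamma\otimes F_\gamma$. Here $\gamma=\alpha+k\delta$ with $k\geq0$ (resp.\ $\gamma=-\alpha+k\delta$ with $k>0$), and $\alpha$ is a positive root of $\dot{\mathfrak g}$. Finally,
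\begin{equation}\label{R0}
\cR^0=\exp\Big(-\sum_{k>0}\sum_{i,j}k\,(q_i-q_i^{-1})(q_j-q_j^{-1})\,\tilde B_{ij}(q^k)\,h_{i,k}\otimes h_{j,-k}\Big),
\end{equation}
where $\tilde B(x)$ is the inverse of the matrix $B(x)=(x^{b_{ij}}-x^{-b_{ij}})$.

Let $V(z)$ be the spectral shift of $V$. On the product of the $\ell$-weight spaces $V_n$ and $W_m$ in $V(z)\otimes W$, the operator $\cR^0$ has a single eigenvalue $\langle n,m\rangle\in1+z\C[[z]]$. This pairing is bimultiplicative, and
\begin{equation}\label{pairing}
\log\langle Y_{i,a},Y_{j,b}\rangle=-\sum_{k>0}\frac{(q_i^k-q_i^{-k})(q_j^k-q_j^{-k})}{k}\,\tilde B_{ij}(q^k)\Big(\frac{za}{b}\Big)^k.
\end{equation}
In particular,
\begin{equation*}
\langle A_{i,a},m\rangle=\frac{m_i(zaq_i)}{m_i(zaq_i^{-1})},\qquad
\langle Y_{i,a},A_Q^{-1}\rangle=\frac{Q_i(zaq_i^{-1})}{Q_i(zaq_i)}.
\end{equation*}

A \textit{twist} is a character $u:\lambda\mapsto u^\lambda$ of $\Lambda$. We put $u_i=u^{\alpha_i}$, and we write $q^{\mu}$ for the twist $\lambda\mapsto q^{(\lambda,\mu)}$. The transfer matrix of $V$ is
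\begin{equation*}
t_V(z,u)=\sum_{\lambda}u^\lambda\,(\Tr_{V(z)_\lambda}\otimes\,\mathrm{id})(\cR^+\cR^0\cR^-).
\end{equation*}
It preserves the weight spaces of every module $W$. On $W_\mu$ it is the transfer matrix of \cite{FH1} for the twist $uq^{\mu}$. Hence these operators commute, and $V\mapsto t_V$ is a ring morphism compatible with spectral shifts.

Let $V^{(j)}$ be the fundamental module with lowest monomial $n_j=Y_{j,q_j}^{-1}$, and let $\chi_j$ be its ordinary character. By (F1), it suffices to consider the operators
\begin{equation*}
t_j(z)=u^{\omega_j}\,t_{V^{(j)}}(z,u)\qquad(j\in I).
\end{equation*}
They are polynomial in the $u_i$, so we also allow $u=(u_i)$ to be any point of $\C^I$. An \textit{eigenvalue} will always mean a joint eigenvalue $\mathsf t=(\mathsf t_j)\in\C[[z]]^I$ of the $t_j(z)$. Its \textit{multiplicity} is the dimension of the generalized eigenspace. The set of eigenvalues on $W_\mu$ is denoted by $\Sp_uW_\mu$. Eigenvalues and multiplicities depend only on the class of $W$ in the Grothendieck ring.

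For any Laurent monomial $m$, define $e(u,m)\in\C[[z]]^I$ by
\begin{equation*}
e_j(u,m)=\sum_n\dim (V^{(j)}_n)\;u^{\omega_j+\wt n}\,\langle n,m\rangle .
\end{equation*}
At $u=0$, only the lowest weight vector of $V^{(j)}$ contributes to $t_j(z)$, and it contributes only through $\cR^0$. So the eigenvalues at $u=0$ are the $e(0,m)$, where $m$ runs over the monomials of $\chi_q(W)$.

Suppose that $W$ is a tensor product of simple modules, with highest monomial $P$. On a product of two simple modules, the $R$-matrix is rational in $z$ up to a scalar series \cite[Chapter 9]{EFK}. It follows that the \textit{normalized eigenvalues} $\bar{\mathsf t}_j=\mathsf t_j/\langle n_j,P\rangle$ are rational functions of bounded degree, with a denominator independent of $u$. For $m=PA_Q^{-1}$, the same normalization gives
\begin{equation}\label{ebar}
\bar e_j(u,m)=\frac{Q_j(zq_j^2)}{Q_j(z)}\sum_n\dim (V^{(j)}_n)\prod_{A_{i,a}}u_i\,\frac{m_i(zaq_i)}{m_i(zaq_i^{-1})},
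\end{equation}
where the product is over the factors $A_{i,a}$ of $n/n_j$.

\subsection{The Bethe equations}

Let $P$ be dominant. We say that $Q$ solves the \textit{Bethe equations} for $(u,P)$ if, for all $i$, the polynomial
\begin{equation*}
H_i(z)=u_i\,P_i(zq_i)\prod_{b_{ij}\neq0}Q_j(zq^{-b_{ij}})+P_i(zq_i^{-1})\prod_{b_{ij}\neq0}Q_j(zq^{b_{ij}})
\end{equation*}
vanishes at each root of $Q_i$. We say that $Q$ is \textit{$P$-admissible} if each $Q_i$ has simple roots, and none of the factors $P_i(zq_i^{\pm1})$, $Q_j(zq^{\pm b_{ij}})$ above vanishes at a root of $Q_i$. For $m=PA_Q^{-1}$, formula (\ref{mi}) gives
\begin{equation}\label{residue}
m_i(zq_i^{-1})+u_i\,m_i(zq_i)=\frac{\Pi_i(z)\,H_i(z)}{Q_i(zq_i^{-2})\,Q_i(z)\,Q_i(zq_i^2)}.
\end{equation}
Here $\Pi_i(z)$ is the product of the $Q_j(zq^k)$ for $j\sim i$ and $k=C_{ij}+2,C_{ij}+4,\ldots,-C_{ij}-2$.

The next theorem is our only input from the category $\cO$.

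\begin{theo}[{\cite[Section 5]{FH1}, \cite{FJMM}}]\label{theoFH}
Let $W$ be a tensor product of simple modules with highest monomial $P$, and let $u$ be very general. Every eigenvalue on $W$ in depth $\beta$ has the form $e(u,PA_Q^{-1})$, where $\deg Q=\beta$ and $Q$ solves the Bethe equations for $(u,P)$.
\end{theo}

The form of the eigenvalues is proved in \cite{FH1} and the equations in \cite{FJMM}. The $u_i$ are formal variables there. One specializes them to numbers which are algebraically independent over a countable field of definition.

\subsection{Regular twists}

\begin{defi}
A twist $u$ is \textit{regular} if $\sigma(u)\neq uq^{2\gamma}$ for all $\sigma\in\mathcal W\setminus\{1\}$ and all $\gamma$ in the root lattice.
\end{defi}

This condition depends only on the $u_i$, and it holds for very general $u$. Taking for $\sigma$ a reflection, we see that a regular twist satisfies
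\begin{equation}\label{nonres}
u^\alpha\notin q^{(\alpha,\alpha)\Z}\quad\text{for every root }\alpha.
\end{equation}

\begin{lemme}\label{leminj}
If $u$ is regular or $u=0$, the map $m\mapsto e(u,m)$ is injective.
\end{lemme}

\begin{proof}
Write $\log\langle Y_{i,a},m\rangle=\sum_{k>0}y_{i,k}(za)^k$. By (\ref{pairing}), the $y_{i,k}$ determine $m$. This settles the case $u=0$. For a regular twist, the coefficient of $z^k$ in $u^{-\omega_j}e_j(u,m)$ is $\sum_iJ_{ji}(q^k,u)\,y_{i,k}$ plus a polynomial in the $y_{i,l}$ with $l<k$, where
\begin{equation*}
J_{ji}(x,u)=\sum_n\dim (V^{(j)}_n)\,u^{\wt n}\sum_{p\in\Z}n_{i,q^p}\,x^p .
\end{equation*}
Let $\rho=\sum\omega_i$ and $\Delta=u^\rho\prod_{\alpha>0}(1-x^{(\alpha,\alpha)}u^{-\alpha})$. By (\ref{nonres}), it suffices to show that $\det J/\Delta$ is a power of $x$ up to sign.

Fix $i$. By (F1), each $\chi_q(V^{(j)})$ is a polynomial in the $Y_{l,a}^{\pm1}$ ($l\neq i$) and the $Y_{i,a}(1+A_{i,aq_i}^{-1})$. The values of these generators at $y=0$ are $s_i$-invariant functions of $u$. By the chain rule, $\det J$ is the product of an $s_i$-invariant function and of $u^{\omega_i}(1-x^{2d_i}u^{-\alpha_i})$. The same is true of $\Delta$, so $\det J/\Delta$ is $\mathcal W$-invariant.

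The poles of this quotient lie on the hypersurfaces $u^{\alpha}=x^{(\alpha,\alpha)}$ with $\alpha>0$. By invariance they also lie on those with $\alpha<0$, so there are none. Both $\det J$ and $\Delta$ are $u^{-\rho}$ times a polynomial in the $u_i$ whose constant term is a power of $x$ up to sign. The quotient is therefore a $\mathcal W$-invariant polynomial in the $u_i$, and so it equals its constant term.
\end{proof}

\begin{lemme}\label{lemweight}
Let $u$ be regular, and let $W$ be a tensor product of simple modules with highest monomial $P$. If $m\leq P$ and $e(u,m)\in\Sp_uW_\mu$, then $\mu=\wt m$.
\end{lemme}

\begin{proof}
By (\ref{ebar}), the value of $\bar e_j(u,m)$ at $z=\infty$ is $(uq^{2\wt P})^{\omega_j}\chi_j(uq^{2\wt m})$. By Theorem \ref{theoFH}, every eigenvalue on $W_\mu$ satisfies
\begin{equation*}
\bar{\mathsf t}_j(\infty)=(uq^{2\wt P})^{\omega_j}\chi_j(uq^{2\mu})
\end{equation*}
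when $u$ is very general, hence for all $u$ by continuity. The $\chi_j$ separate the $\mathcal W$-orbits of twists. Thus $\sigma(uq^{2\mu})=uq^{2\wt m}$ for some $\sigma\in\mathcal W$. Regularity gives $\sigma=1$, and then $\mu=\wt m$.
\end{proof}

\section{Monodromy-free monomials}\label{sectop}

In this section we attach a difference equation to each monomial and state the main theorem. We then show that limits of solutions of the Bethe equations give monodromy-free monomials, and conversely. No representation of $\Uqg$ is used in the proofs of this section.

\subsection{A difference equation}

Choose $\epsilon_i\in\Z/2\Z$ such that $\epsilon_j\equiv\epsilon_i+\min(d_i,d_j)$ for $i\sim j$. A \textit{letter} is a pair $(i,s)\in I\times\Z$ with $s\equiv\epsilon_i$. A pair $(i,p)$ is a \textit{gap} if $(i,p\pm d_i)$ are letters.

Let $[i,s]$ be the class of the letter $(i,s)$, with $s$ taken modulo $2d_i$. Join $[i,s]$ and $[j,s']$ by an edge if $i\sim j$ and $s'-s$ is an odd multiple of $\min(d_i,d_j)$. The result is a simply-laced Dynkin diagram. It is that of $\dot{\mathfrak g}$ in simply-laced types, and it has type $A_{2n-1}$, $D_{n+1}$, $E_6$, $D_4$ when $\dot{\mathfrak g}$ has type $B_n$, $C_n$, $F_4$, $G_2$ respectively. The neighbours of $[i,s]$, each listed once, are
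\begin{equation}\label{neighbours}
[j,s+k+d_j]\qquad(j\sim i,\ k\in K_{ij}),
\end{equation}
and $|k|<d_j$ for all these $k$.

Let $G$ be the simply connected group of this diagram. For a vertex $\imath$, let $f_\imath$ be the negative Chevalley generator, and let $v_\imath$ be a highest weight vector of the fundamental representation of $G$. Let $N\subset G$ be the unipotent subgroup whose Lie algebra is generated by the $f_\imath$.

Let $u$ be a twist, and choose $\zeta_i$ with $\zeta_i^{2d_i}=u_i$. Let $\theta$ be the automorphism of $G$, product of a diagram automorphism and of a conjugation by the torus, such that $\theta(f_{[i,s]})=\zeta_i^2f_{[i,s+2]}$. The positive roots $\alpha$ of $\dot{\mathfrak g}$ are the sums of the classes of positive roots of $G$ under the diagram automorphism. The class corresponding to $\alpha$ has $d=(\alpha,\alpha)/2$ elements, and $\theta^d$ acts by $u^\alpha$ on the associated root spaces of $\mathrm{Lie}\,N$. By (\ref{nonres}), if $u$ is regular then
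\begin{equation}\label{theta}
\theta\text{ has no eigenvalue in }q^{2\Z}\text{ on }\mathrm{Lie}\,N.
\end{equation}

For a Laurent monomial $m$, a letter $(i,s)$ and integers $a\leq b$, put
\begin{equation*}
\tau_{i,s}=\zeta_i^s\,m_i(zq^s),\qquad
\cA_s=\prod_{i:\ \epsilon_i\equiv s}\exp(\tau_{i,s}f_{[i,s]}),\qquad
g_{a,b}=\cA_a\cA_{a+1}\cdots\cA_{b-1}.
\end{equation*}
The factors of $\cA_s$ commute, and $\cA_{s+2}(z)=\theta(\cA_s(zq^2))$.

\begin{defi}
Let $u$ be regular. The monomial $m$ is \textit{monodromy-free} if the equation
\begin{equation}\label{oper}
\theta\big(g(zq^2)\big)=g(z)\,\cA_0(z)\cA_1(z)
\end{equation}
has a solution $g\in N(\C(z))$.
\end{defi}

In simply-laced types, (\ref{oper}) says that a Miura $q$-oper is gauge equivalent to a constant connection, as in \cite{FKSZ}. In the other types it is twisted by the diagram automorphism which defines the Langlands dual of $\mathfrak g$.

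\begin{lemme}\label{lemlocal}
The monomial $m$ is monodromy-free if and only if, for each $z_0\in\C^\times$, the product $g_{2a,2b}$ is regular at $z_0$ for $a\ll0\ll b$.
\end{lemme}

\begin{proof}
Put $\cA=\cA_0\cA_1$, so that $g_{2a,2b}$ is the ordered product of the $\theta^k(\cA(zq^{2k}))$ for $a\leq k<b$. A rational function has finitely many poles. Hence the condition of the lemma is unchanged if $\cA$ is replaced by $g(z)\cA(z)\theta(g(zq^2))^{-1}$ with $g\in N(\C(z))$. In particular it is necessary.

To prove that it is sufficient, we reduce $\cA$ to 1 by such transformations, one step of the lower central series of $N$ at a time. At each step $\cA$ becomes a vector-valued rational function $a(z)$, to which we may add any function $\theta c(zq^2)-c(z)$ with $c$ rational. In this way we move all the poles of $a$ in a class $z_0q^{2\Z}$ to the single point $z_0$. The condition says that $\sum_k\theta^ka(zq^{2k})$ has no pole at $z_0$, so $a$ now has none. Thus $a$ is a Laurent polynomial, and (\ref{theta}) allows us to remove it.
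\end{proof}

\subsection{The type of a monomial and the main theorem}

Let $m$ be monodromy-free and let $g$ solve (\ref{oper}). Define $g_b$ for $b\in\Z$ by $g_0=g$ and $g_{b+1}=g_b\cA_b$. Then $g_{b+2}(z)=\theta(g_b(zq^2))$. For a gap $(i,p)$, the vector $g_bv_{[i,p+d_i]}$ is the same for all $b$ with $p-d_i<b\leq p+d_i$, and its highest weight coordinate is 1.

Consequently there is a unique polynomial $Q_i$ with constant term 1 such that, for every gap $(i,p)$, the vector
\begin{equation*}
\Psi_{i,p}(z)=Q_i(zq^p)\,g_p(z)\,v_{[i,p+d_i]}
\end{equation*}
has neither zeros nor poles on $\C^\times$. It does not depend on $g$, because $g_p=g_{2a}\,g_{2a,p}$ and $g_{2a}$ is regular at any given point for $a\ll0$.

\begin{defi}
The tuple $Q$ is the \textit{denominator} of $m$, and $P=mA_Q$ is its \textit{type}. The set of monodromy-free monomials of type $P$ is denoted by $\Op_u(P)$, and its subset of weight $\mu$ by $\Op_u(P)_\mu$.
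\end{defi}

Let $(i,s)$ be a letter and $\imath=[i,s]$. The vector $v_\im\wedge f_\imath v_\imath$ is a highest weight vector of the same weight as $\bigotimes_{\jmath\sim\imath}v_\jmath$. Let $\iota$ be the isomorphism between the simple $G$-modules generated by these two vectors which sends the second to the first. Since $g_{s+1}v_\imath=g_s(v_\imath+\tau_{i,s}f_\imath v_\imath)$, formulas (\ref{mi}) and (\ref{neighbours}) give
\begin{equation}\label{Psisys}
\Psi_{i,s-d_i}\wedge\Psi_{i,s+d_i}=\zeta_i^s\,P_i(zq^s)\ \iota\Big(\bigotimes_{j\sim i}\bigotimes_{k\in K_{ij}}\Psi_{j,s+k}\Big).
\end{equation}
The left side has no poles on $\C^\times$, and the tensor on the right has no zeros. Hence \textit{the type $P$ is dominant}.

\begin{ex}\label{exsl2}
Let $\mathfrak g=\slh$ and $\epsilon_1=0$. Equation (\ref{oper}) reads $u_1g(zq^2)-g(z)=m_1(z)$. Writing $g(zq)=\tilde Q(z)/Q(z)$, we see that $\Op_u(P)$ corresponds to the pairs of coprime polynomials such that
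\begin{equation*}
u_1\,Q(zq^{-1})\,\tilde Q(zq)-Q(zq)\,\tilde Q(zq^{-1})=P_1(z),\qquad Q(0)=1.
\end{equation*}
\end{ex}

\begin{theo}\label{theomain}
Let $u$ be a regular twist.
\begin{enumerate}[(i)]
\item The map $m\mapsto e(u,m)$ is a bijection from the set of monodromy-free monomials onto the set of eigenvalues which occur in finite-dimensional $\Uqg$-modules.
\item Under this bijection, for every dominant monomial $P$ and every weight $\mu$,
\begin{equation}\label{incl}
\Op_u(P)_\mu\ \subset\ \Sp_u L(P)_\mu\ \subset\ \Sp_u M(P)_\mu\ \subset\ \bigsqcup_{P'\leq P}\Op_u(P')_\mu .
\end{equation}
\end{enumerate}
\end{theo}

The proof is completed in Section \ref{sectproof}.

\subsection{Limits of solutions of the Bethe equations}

\begin{prop}\label{proplimit}
Let $(u',P',Q')$ run over a sequence of bounded degrees which converges coefficientwise to $(u,P,Q)$, with $u$ regular. Suppose that $Q'$ solves the Bethe equations for $(u',P')$, and that all the roots of $Q'$ are simple and lie in different orbits. Then $m=PA_Q^{-1}$ is monodromy-free, and its denominator divides $Q$.
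\end{prop}

\begin{proof}
We mark with a prime the objects attached to $u'$ and $P'A_{Q'}^{-1}$, choosing $\zeta_i'\to\zeta_i$. Fix $z_0\in\C^\times$. For $a\ll0$, the polynomials $Q_j(zq^r)$ with $|r-a|\leq3$ do not vanish on some closed disc $\Omega$ centred at $z_0$. The same is then true for $Q'$, far enough in the sequence. We claim that for every gap $(i,p)$ with $p\geq a$,
\begin{equation}\label{regular}
Q'_i(zq^p)\,g'_{a,p}(z)\,v_{[i,p+d_i]}\quad\text{is regular on }\Omega.
\end{equation}

Let $z_1\in\Omega$. There is at most one gap $(j,r)$ with $Q'_j(z_1q^r)=0$, and $|r-a|>3$ for this gap. If there is none, or if $r<a-3$, then all the $\tau'_{i,s}$ with $s\geq a$ are regular at $z_1$.

Suppose that $r>a+3$, and put $\jmath=[j,r+d_j]$. Only $\tau_\pm=\tau'_{j,r\pm d_j}$ can have a pole at $z_1$. These poles are simple, and $\tau_-+\tau_+$ is regular by (\ref{residue}). Consider a letter $(i,s)$ with $|s-r|<d_j$, and put $\imath=[i,s]$. If $\imath$ is not adjacent to $\jmath$, then $f_\imath$ commutes with $f_\jmath$. If it is adjacent, then $\tau'_{i,s}$ vanishes at $z_1$ by (\ref{mi}). In both cases
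\begin{equation*}
\exp(\tau_-f_\jmath)\exp(\tau'_{i,s}f_\imath)\exp(-\tau_-f_\jmath)=\exp\big(\tau'_{i,s}f_\imath+\tau_-\tau'_{i,s}[f_\jmath,f_\imath]\big)
\end{equation*}
is regular at $z_1$. So for $r-d_j<b\leq r+d_j$, the element $g'_{a,b}$ is a regular element multiplied on the right by $\exp(\tau_-f_\jmath)$. For all other $b\geq a$, it is regular. This proves (\ref{regular}).

The vectors (\ref{regular}) converge uniformly on a small circle around $z_0$. By the maximum principle, $Q_i(zq^p)g_{a,p}v_{[i,p+d_i]}$ is regular at $z_0$. For $b\gg0$, it follows that $g_{a,b}v_\imath$ is regular at $z_0$ for every vertex $\imath$. The map $g\mapsto(gv_\imath)_\imath$ is a closed embedding of $N$, so $g_{a,b}$ is regular at $z_0$. By Lemma \ref{lemlocal}, $m$ is monodromy-free. The regularity of the vectors above shows that its denominator divides $Q$.
\end{proof}

\subsection{Bethe varieties}\label{sectbethe}

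Fix $\beta=\sum\beta_i\alpha_i$ with $\beta_i\in\mathbb N$, and integers $w_i\geq2\beta_i$. Let $\cB$ be the affine space of pairs $(u,S)$, where $u\in\C^I$ and $S$ is a dominant monomial with $\deg S_i\leq w_i$. The coordinates on $\cB$ are the $u_i$ and the non-constant coefficients of the $S_i$.

\begin{defi}
For $P$ dominant, the \textit{Bethe variety} $\cX(P,\beta)$ is the set of triples $(u,S,Q)$ such that $(u,S)\in\cB$, and $Q$ is a $P$-admissible solution of degree $\beta$ of the Bethe equations for $(u,PS)$. Its closure in $\cB\times\{Q\mid\deg Q=\beta\}$ is denoted by $\overline{\cX}(P,\beta)$.
\end{defi}

\begin{lemme}\label{lemdense}
The variety $\cX(P,\beta)$ is a bundle of affine spaces over the set of pairs $(u,Q)$ with $Q$ $P$-admissible. It is irreducible of dimension $\dim\cB$. In particular, a Zariski closed subset of $\overline{\cX}(P,\beta)$ whose image in $\cB$ is Zariski dense is equal to $\overline{\cX}(P,\beta)$.
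\end{lemme}

\begin{proof}
Fix $u$ and $Q$. By admissibility, the $2\beta_i$ points $xq_i^{\pm1}$, for $x$ a root of $Q_i$, are distinct. As $w_i\geq2\beta_i$, the values of $S_i$ at these points can be prescribed freely. The equation at $x$ expresses $S_i(xq_i^{-1})$ as a multiple of $S_i(xq_i)$. So the equations are $\sum\beta_i$ independent affine conditions on $S$.
\end{proof}

We say that $S$ is \textit{separated from} $P$ if $\deg S_i=w_i$ for all $i$, and the $\sum w_i$ roots of $S$ lie in different orbits, none of which contains a root of $P$. When $P=1$ we simply say that $S$ is \textit{separated}. A triple $(0,S,Q)$ with $\deg Q=\beta$ is \textit{dilute} if $S$ is separated from $P$ and $Q_i(zq_i)$ divides $S_i(z)$ for all $i$. Dilute triples belong to $\cX(P,\beta)$.

\begin{prop}\label{propdeform}
Let $(u,S)\in\cB$ with $u$ regular. Let $m$ be a monodromy-free monomial of type $PS$, whose denominator $Q$ has degree $\beta$. Then $(u,S,Q)\in\overline{\cX}(P,\beta)$.
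\end{prop}

\begin{proof}
Choose finitely many points $z_0$, distinct modulo $q^{2\Z}$, and an integer $l$, such that each root of each $Q_i$ has the form $z_0q^p$ for a gap $(i,p)$ with $|p|\leq l$. We only consider gaps with $|p|\leq l+6$ and letters with $|s|\leq l+3$. Around each $z_0$ choose a small closed disc $\Omega$, such that the translates $q^r\Omega$ ($|r|\leq l+6$) of these discs are disjoint whenever their centres are different.

\smallskip
\textit{Step 1: a general translate.} For $h\in G$ and a gap $(i,p)$, put $\imath=[i,p+d_i]$. Let $X_{i,p}(z)$ and $\tilde X_{i,p}(z)$ be the coordinates of $h\Psi_{i,p}(z)$ on the weight vectors $v_\imath$ and $f_\imath v_\imath$. For $h=1$ we have $X_{i,p}(z)=Q_i(zq^p)$. We claim that for $h$ in a dense Zariski open set, the following holds on $\C^\times$.
\begin{enumerate}[(a)]
\item Each $X_{i,p}$ has simple zeros, and has no zero in common with $P_i(zq^{p\pm d_i})$.
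\item The functions $X_{i,p}$ and $X_{j,r}$ have no common zero if $j\neq i$, or if $j=i$ and $r=p\pm2d_i$.
\end{enumerate}

Since $\Psi_{i,p}$ has no zeros or poles, it takes its values in the orbit $Gv_\imath$, and defines a morphism from $\C^\times$ to a partial flag variety. The zeros of $X_{i,p}$ are the pull-back of a translate of a Schubert divisor. So (a) follows from Kleiman's transversality theorem \cite{Kl}.

For (b), fix $z$. As a function of $h$, $X_{i,p}(z)$ is a translate of a principal minor, so it is an irreducible element of the factorial ring $\C[G]$. Two such functions are proportional only if they come from proportional vectors in the same fundamental representation. This cannot happen if $j\neq i$. If $j=i$ and $r=p\pm2d_i$, then by (\ref{Psisys}) it happens for finitely many $z$ only. Hence the set of $(h,z)$ where both functions vanish has dimension less than $\dim G$. This proves (b).

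Now apply $h$ to (\ref{Psisys}), in which the type is $PS$, and take the coordinate on $v_\imath\wedge f_\imath v_\imath$. We obtain
\begin{equation*}
\tau^h_{i,s}:=\zeta_i^s\,(P_iS_i)(zq^s)\,\frac{\prod_{j\sim i}\prod_{k\in K_{ij}}X_{j,s+k}}{X_{i,s-d_i}\,X_{i,s+d_i}}
=\frac{\tilde X_{i,s+d_i}}{X_{i,s+d_i}}-\frac{\tilde X_{i,s-d_i}}{X_{i,s-d_i}}.
\end{equation*}
Adding two consecutive identities and using (b), we find that
\begin{equation}\label{localBethe}
\tau^h_{i,p-d_i}+\tau^h_{i,p+d_i}\quad\text{is regular at the zeros of }X_{i,p}.
\end{equation}

\smallskip
\textit{Step 2: the new roots.} Let $h$ tend to 1 within the open set of Step 1. Let $Q^h_i$ be the polynomial with constant term 1 whose roots are the points $zq^p$, where $z$ is a zero of $X_{i,p}$ in one of the discs $\Omega$. By Rouch\'e's theorem, $\deg Q^h=\beta$ and $Q^h\to Q$. On each disc,
\begin{equation*}
X_{i,p}(z)=Q^h_i(zq^p)\,E_{i,p}(z),
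\end{equation*}
where $E_{i,p}$ is holomorphic and tends uniformly to 1. By (a) and (b), $Q^h$ is $P$-admissible, and the factor $\Pi_i$ of (\ref{residue}) formed with $Q^h$ does not vanish at the roots of $Q_i^h$.

\smallskip
\textit{Step 3: the new monomial $S$.} On the union of the discs $q^s\Omega$, where $(i,s)$ is a letter, define a holomorphic function $\tilde S_i$ by
\begin{equation*}
\tilde S_i(zq^s)=S_i(zq^s)\,\frac{\prod_{j\sim i}\prod_{k\in K_{ij}}E_{j,s+k}(z)}{E_{i,s-d_i}(z)\,E_{i,s+d_i}(z)}.
\end{equation*}
It tends uniformly to $S_i$, and $\tau^h_{i,s}=\zeta_i^s\,\tilde S_i(zq^s)\,(PA_{Q^h}^{-1})_i(zq^s)$.

Let $S_i^h$ be the unique polynomial in $S_i+\C z+\cdots+\C z^{2\beta_i}$ which agrees with $\tilde S_i$ at the $2\beta_i$ zeros of $Q_i^h(zq_i^{-1})Q_i^h(zq_i)$. Hermite's contour integral for the interpolation polynomial shows that $S_i^h\to S_i$, even if these zeros collide in the limit.

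Replacing $\tilde S_i$ by $S_i^h$ changes $\tau^h_{i,s}$ by a holomorphic function. By (\ref{localBethe}) and (\ref{residue}), the tuple $Q^h$ therefore solves the Bethe equations for $(u,PS^h)$. Thus $(u,S^h,Q^h)$ belongs to $\cX(P,\beta)$, and it tends to $(u,S,Q)$.
\end{proof}

\section{Spectral varieties of standard modules}\label{sectspec}

We keep the notation of Section \ref{sectbethe}. We assemble the eigenvalues on $L(P)\otimes M(S)$ into a variety, show that the Bethe variety gives one of its components, and prove that for $P=1$ there is no other.

\subsection{Construction}

Write $S_i(z)=\prod_{k=1}^{w_i}(1-c_{i,k}z)$, and consider the module $L(P)\otimes\bigotimes_{i,k}V_{i,1/c_{i,k}}$. We call its fundamental factors \textit{sites}, and $i$ is the colour of the site $(i,k)$. Its weight space $E$ of depth $\beta$ does not depend on $c$ as a vector space.

The $R$-matrix on $V^{(j)}(z)\otimes V_{i,1/c}$ is a power series in $zc$. Hence the coefficients of the $t_j(z)$ belong to $\End(E)\otimes\C[u,c]$, and we may allow some $c_{i,k}$ to be zero. The eigenvalues and their multiplicities depend only on $(u,S)$, and not on the order of the sites. This follows from (F1) when no $c_{i,k}$ is zero, and by continuity in general.

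\begin{defi}
The \textit{spectral variety} $\Sigma(P,\beta)$ is the set of triples $(u,S,\mathsf t)$, where $(u,S)\in\cB$ and $\mathsf t$ is an eigenvalue on $E$.
\end{defi}

\begin{lemme}\label{lemsigma}
\begin{enumerate}[(i)]
\item The set $\Sigma(P,\beta)$ is an affine variety. Each of its irreducible components is finite and surjective over $\cB$, and its projection to $\cB$ is open for the classical topology.
\item Counted with multiplicities, the eigenvalues over $(u,S)$ are those of $L(P)\otimes M(S)$ in depth $\beta$, together with copies of those in depths $\beta'<\beta$. The latter appear only if $\deg S_i<w_i$ for some $i$.
\end{enumerate}
\end{lemme}

\begin{proof}
(i) Consider the commutative $\C[\cB]$-algebra generated by the coefficients of the $t_j(z)$. It acts faithfully on $E\otimes\C[u,c]$, which is free of finite rank over $\C[\cB]$. So it is finite and torsion-free over $\C[\cB]$, and its maximal spectrum is $\Sigma(P,\beta)$. Torsion-freeness implies that every component dominates $\cB$. A finite surjective morphism from an irreducible variety to a smooth variety is open.

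(ii) Put the sites with $c_{i,k}=0$ at the end of the tensor product. On such a site, $\cR$ is the sum of $\cR^\infty$ and of terms which strictly lower the weight of the site. Therefore the $t_j(z)$ are block triangular with respect to the total weight of these sites. Their factors $\cR^\infty$ are exactly those omitted in our definition of $t_V$. So the diagonal blocks are copies of the operators $t_j(z)$ on weight spaces of $L(P)\otimes M(S)$, with the same $u$. The depth $\beta$ occurs once, for the highest weight of these sites.
\end{proof}

Define
\begin{equation*}
\phi_P(u,S,Q)=\big(u,\,S,\,e(u,PSA_Q^{-1})\big).
\end{equation*}
Its coefficients are polynomials in $u$ and in the coefficients of $S$ and $Q$. So the inverse image under $\phi_P$ of a subvariety of a spectral variety is Zariski closed.

\subsection{Limits of eigenvalues}

The next lemma controls the roots of $Q$ when an eigenvalue varies.

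\begin{lemme}\label{lemescape}
Let $\phi_P(u',S',Q')$ run over a sequence in $\Sigma(P,\beta)$, with $\deg Q'=\beta$, which converges to $\xi=(u,S,\mathsf t)$.
\begin{enumerate}[(i)]
\item If $u$ is regular, then a subsequence of the $Q'$ converges coefficientwise to some $Q$, and $\xi=\phi_P(u,S,Q)$.
\item If $\xi=\phi_P(0,S,Q^0)$ with $\deg Q^0=\beta$, then $Q'\to Q^0$.
\end{enumerate}
\end{lemme}

\begin{proof}
Passing to a subsequence, we may assume that all the roots of $Q'$ converge in $\mathbb P^1$. Let $Q$ be the tuple formed by the limits which lie in $\C^\times$. Let $\gamma=\sum\gamma_i\alpha_i$, where $\gamma_i$ roots of colour $i$ tend to 0.

The normalized eigenvalues have bounded degree, and a denominator with constant term 1 which depends polynomially on $S'$. So they converge to $\bar{\mathsf t}_j(z)$ at $z=0$ and at all but finitely many other points. Taking the limit in (\ref{ebar}) at a general point $z$, we obtain an identity of rational functions
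\begin{equation}\label{escape}
\bar{\mathsf t}_j=q^{2(\omega_j,\gamma)}\ \bar e_j\big(uq^{-2\gamma},\,PSA_Q^{-1}\big).
\end{equation}

(i) At $z=0$, (\ref{escape}) reads $u^{\omega_j}\chi_j(u)=u^{\omega_j}\chi_j(uq^{-2\gamma})$. Since $u$ is regular, $\gamma=0$. No root tends to 0, so $Q'\to Q$ coefficientwise.

(ii) Now (\ref{escape}) says that $Q^0_j(zq_j^2)/Q^0_j(z)$ and $Q_j(zq_j^2)/Q_j(z)$ are proportional. The divisor of $Q_j/Q_j^0$ on $\C^\times$ is then invariant under $q_j^2$, hence zero. So $Q=Q^0$. As $\deg Q^0=\beta$, no root tends to 0 or $\infty$. This applies to every subsequence, so $Q'\to Q^0$.
\end{proof}

\subsection{The Bethe component}

\begin{prop}\label{propbethe}
The closure of $\phi_P(\cX(P,\beta))$ is an irreducible component of $\Sigma(P,\beta)$. The image of a dilute triple is an eigenvalue of multiplicity one, and it lies on no other component.
\end{prop}

\begin{proof}
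Let $(0,S,Q^0)$ be dilute. By (F2) and (F3), the monomial $PSA_{Q^0}^{-1}$ has multiplicity one in $L(P)\otimes M(S)$. By Lemma \ref{leminj}, $\xi=\phi_P(0,S,Q^0)$ is an eigenvalue of multiplicity one. Near $\xi$, the variety $\Sigma(P,\beta)$ is thus the graph of a holomorphic map on an open subset of $\cB$. In particular, a single component contains $\xi$.

Keep $S$ fixed, and let $u$ be small and very general. By Theorem \ref{theoFH}, the point of this graph over $(u,S)$ is $\phi_P(u,S,Q)$ for a solution $Q$ of the Bethe equations. By Lemma \ref{lemescape}(ii), $Q$ is close to $Q^0$, so it is $P$-admissible.

This holds for every $S$ separated from $P$. Hence $\phi_P^{-1}(\Sigma(P,\beta))\cap\cX(P,\beta)$ has Zariski dense image in $\cB$. By Lemma \ref{lemdense}, $\phi_P$ maps all of $\overline{\cX}(P,\beta)$ to $\Sigma(P,\beta)$. The image is irreducible and dominates $\cB$, so its closure is a component.
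\end{proof}

\subsection{Irreducibility}

\begin{theo}\label{theoirr}
If $w_i\geq3\beta_i$ for all $i$, then $\Sigma(1,\beta)$ is irreducible.
\end{theo}

\begin{cor}\label{coreigen}
Let $u$ be regular and $P$ dominant. Every eigenvalue on $M(P)$ in depth $\beta$ has the form $e(u,m)$, where $m=PA_Q^{-1}$ with $\deg Q=\beta$. The monomial $m$ is monodromy-free, and its denominator divides $Q$.
\end{cor}

We first show that, for a given $\mathfrak g$, the theorem implies the corollary. We then prove the theorem for $\slh$. The corollary for $\slh$ is used to prove the theorem in general.

\begin{proof}[Proof that Theorem \ref{theoirr} implies Corollary \ref{coreigen}]
Take $w_i\geq\max(3\beta_i,\deg P_i)$. By Lemma \ref{lemsigma}(ii), the eigenvalue is a point of $\Sigma(1,\beta)$ over $(u,S)=(u,P)$.

By the theorem and Proposition \ref{propbethe}, $\phi_1(\cX(1,\beta))$ is a dense constructible subset of $\Sigma(1,\beta)$, so it is dense for the classical topology. By Lemma \ref{lemdense}, the triples $(u',S',Q')$ such that the roots of $Q'$ lie in different orbits are dense in $\cX(1,\beta)$. Our point is therefore a limit of images of such triples.

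By Lemma \ref{lemescape}(i) we may assume that $Q'\to Q$, and the eigenvalue is $e(u,PA_Q^{-1})$. Lemma \ref{lemweight} gives $\deg Q=\beta$. The last assertion is Proposition \ref{proplimit}.
\end{proof}

\subsubsection{The case of $\slh$}

Let $S$ be separated. By Lemma \ref{lemsigma}(i), every component of $\Sigma(1,\beta)$ has a point over $(0,S)$. This point corresponds to a monomial of $M(S)$, which is a product of one monomial for each site. For $\slh$ these monomials are $Y_{1,a}$ or $Y_{1,a}A_{1,aq}^{-1}$, so the point is the image of a dilute triple. By Proposition \ref{propbethe}, there is only one component. Thus Theorem \ref{theoirr} and Corollary \ref{coreigen} hold for $\slh$.

\subsubsection{Reduction to rank one}

For $i\in I$, the Drinfeld generators of index $i$ generate a subalgebra $\mathcal U_i$ isomorphic to $\mathcal U_{q_i}(\slh)$. For a monomial $m$, let $m^{(i)}$ be its part in the variables $Y_{i,a}$, regarded as a monomial for $\mathcal U_i$. For a single polynomial $R$, put $A_{i,R}=\prod_{R(x)=0}A_{i,x}$.

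\begin{lemme}\label{lemaxis}
Suppose that $u_j=0$ for $j\neq i$, and that $u_i$ is regular for $\mathcal U_i$. Then every eigenvalue on $M(S)$ in depth $\beta$ has the form $e(u,m)$ with $m=m'A_{i,R'}^{-1}$, where $m'$ is an $i$-dominant monomial of $M(S)$ and $\wt m=\wt S-\beta$. Moreover, $m^{(i)}$ is monodromy-free for $\mathcal U_i$, and its denominator divides $R'$.
\end{lemme}

\begin{proof}
Only the weights $-\omega_j+k\alpha_i$ of $V^{(j)}$ contribute to $t_j(z)$. Together they form a trivial $\mathcal U_i$-module if $j\neq i$. If $j=i$, they form the two-dimensional $\mathcal U_i$-module with lowest monomial $n_i$.

In $\cR^-$, only the factors with $\alpha=\alpha_i$ act non-trivially on these weight spaces. Since we take a trace, only the factors with $\alpha=\alpha_i$ contribute in $\cR^+$ as well. The corresponding root vectors are the Drinfeld generators of index $i$, up to signs and factors $k_i^{\pm1}$. These factors are exactly those of the universal $R$-matrix of $\mathcal U_i$ \cite{Da}.

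Next write $\cR^0=\cR^0_i\cR^0_\perp$, where $\cR^0_i$ is the factor (\ref{R0}) for $\mathcal U_i$. Thus $\cR^0_\perp$ is given by (\ref{R0}) with $1/B_{ii}$ subtracted from the entry $\tilde B_{ii}$. The modified symmetric matrix kills the $i$-th column of $B$. So both tensor factors of $\cR^0_\perp$ lie in the algebra $\mathcal H_i$ of elements of the $\ell$-Cartan subalgebra which commute with $\mathcal U_i$.

It follows that $t_j(z)$ is a series in $\mathcal H_i$ for $j\neq i$. Also, $t_i(z)$ is the product of such a series and of the transfer matrix of $\mathcal U_i$ with twist $u_i$. There is a corresponding factorization $\langle n,m\rangle=\langle n,m\rangle_i\langle n,m\rangle_\perp$. The first factor is the pairing of $n^{(i)}$ and $m^{(i)}$ for $\mathcal U_i$. The second is unchanged when $n$ or $m$ is multiplied by some $A_{i,a}$.

Take a composition series of $M(S)$ for the algebra generated by $\mathcal U_i$ and the $\ell$-Cartan subalgebra. Each quotient is a simple $\mathcal U_i$-module on which $\mathcal H_i$ acts by scalars. Its highest monomial is an $i$-dominant monomial $m'$ of $M(S)$. This simple module is a constituent of a standard $\mathcal U_i$-module, so Corollary \ref{coreigen} for $\mathcal U_i$ applies to it and provides the polynomial $R'$. By the factorization above, the resulting eigenvalue of the $t_j(z)$ is $e(u,m'A_{i,R'}^{-1})$.
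\end{proof}

\subsubsection{The general case}

\begin{proof}[Proof of Theorem \ref{theoirr}]
Let $\Sigma_1$ be a component of $\Sigma(1,\beta)$, and fix a separated $S^0$. A point of $\Sigma_1$ over $(0,S^0)$ has the form $\xi=\phi_1(0,S^0,Q^0)$, where $S^0A_{Q^0}^{-1}$ is a monomial of $M(S^0)$. Each root of $Q^0$ lies in the orbit of exactly one site, and we say that this site \textit{carries} it. A site is \textit{occupied} if it carries a root.

Choose $\xi$ with as many occupied sites as possible. If each site carries at most one root, then $(0,S^0,Q^0)$ is dilute, and $\Sigma_1$ is the component of Proposition \ref{propbethe}. So suppose that some site $\kappa$ carries at least two roots. We shall find a point of $\Sigma_1$ over $(0,S^0)$ with more occupied sites.

\smallskip
\textit{Step 1: a slice.} By (F3), the monomial of the site $\kappa$ is not $i$-dominant for some $i$. Each occupied site of colour $i$ carries a root of colour $i$, so at least $2\beta_i$ sites of colour $i$ are unoccupied. Write $S^0=S'F^0$, where $F^0$ consists of $2\beta_i$ of these sites.

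Let $\cB'\subset\cB$ be the set of pairs $(u,S'F)$, where $u_j=0$ for $j\neq i$, and $F$ is a dominant monomial in the $Y_{i,a}$ of degree at most $2\beta_i$. With coordinates $(u_i,F)$, this is the space $\cB$ for $\mathcal U_i$ with $2\beta_i$ sites.

\smallskip
\textit{Step 2: the eigenvalues near $\xi$.} Let $(u_i,F)\in\cB'$ be very general and close to $(0,F^0)$. Then $u_i$ is regular for $\mathcal U_i$, and $S'F$ is separated. By Lemma \ref{lemsigma}(i), $\Sigma_1$ has a point over $(u_i,F)$ which is close to $\xi$. By Lemma \ref{lemaxis}, this point is $\phi_1(u,S'F,Q)$ with $\deg Q=\beta$. By Lemma \ref{lemescape}(ii), $Q$ is close to $Q^0$. Put $m=S'FA_Q^{-1}$.

For $j\neq i$, the roots of $Q_j$ are those of a monomial of $M(S'F)$. They have the form $aq^p$, with $a$ a root of $S'F$ and $p$ bounded. The monomial $S'$ is fixed, and the sites of $F^0$ carry no root of $Q^0$. Since $Q$ is close to $Q^0$, we get $Q_j=Q_j^0$ for $j\neq i$.

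Let $R$ be the denominator of $m^{(i)}$. It divides $Q_i$. Let $\hat Q$ be obtained from $Q$ by replacing $Q_i$ with $Q_i/R$, and put $n=S'A_{\hat Q}^{-1}$. The type of $m^{(i)}$ is $n^{(i)}F$. It is dominant, so by (\ref{mi})
\begin{equation*}
\hat Q_i(zq_i^{-1})\,\hat Q_i(zq_i)\quad\text{divides}\quad F_i(z)\,S'_i(z)\prod_{j\sim i}\prod_{k\in K_{ij}}Q^0_j(zq^k).
\end{equation*}
The right side has only one zero in the orbit of a root of $F$, so $\hat Q_i$ has no root in such an orbit. Hence $n$ is $i$-dominant, and the roots of $\hat Q_i$ lie in a finite set independent of $(u_i,F)$. Since $Q_i$ is close to $Q_i^0$, the polynomial $\hat Q_i$ divides $Q_i^0$.

\smallskip
\textit{Step 3: moving the other roots.} Put $r=\deg R$. By Proposition \ref{propdeform} for $\mathcal U_i$, the triple $(u_i,F,R)$ belongs to the closed rank one Bethe variety $\overline{\cX}(n^{(i)},r\alpha_i)$. More precisely, it belongs to the Zariski closed subset
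\begin{equation*}
Z_{\hat Q}=\big\{(u_i,F,R)\in\overline{\cX}(n^{(i)},r\alpha_i)\ \big|\ \big(u,\,S'F,\,e(u,nFA_{i,R}^{-1})\big)\in\Sigma_1\big\}.
\end{equation*}
There are finitely many possibilities for $\hat Q$. For one of them, the image of $Z_{\hat Q}$ in $\cB'$ is therefore Zariski dense. By Lemma \ref{lemdense}, this $Z_{\hat Q}$ is all of $\overline{\cX}(n^{(i)},r\alpha_i)$. In particular it contains a dilute triple $(0,F^0,R^0)$. Thus $\Sigma_1$ contains the point over $(0,S^0)$ given by the monomial $nF^0A_{i,R^0}^{-1}$.

\smallskip
\textit{Step 4: counting.} The new monomial is obtained from that of $\xi$ by removing $r$ roots of colour $i$ from the sites of $S'$, and occupying $r$ sites of $F^0$. By (F3), a site which loses all its roots carried exactly one. The site $\kappa$ loses at least one root, because $n$ is $i$-dominant, and it remains occupied. So at most $r-1$ sites become unoccupied. The number of occupied sites has increased, which contradicts the choice of $\xi$.
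\end{proof}

\section{Decomposition of the spectrum}\label{sectdecomp}

We now prove Theorem \ref{theomain}, and then describe the components of all the spectral varieties. Completeness follows from this description.

\subsection{The correspondence}\label{sectproof}

\begin{proof}[Proof of Theorem \ref{theomain}]
Let $m\in\Op_u(P)_\mu$ have denominator $Q$, and put $\beta=\deg Q$. By Proposition \ref{propdeform} with $S=1$, the triple $(u,1,Q)$ lies in $\overline{\cX}(P,\beta)$. By Proposition \ref{propbethe}, $\phi_P(u,1,Q)\in\Sigma(P,\beta)$. By Lemma \ref{lemsigma}(ii), $e(u,m)$ is then an eigenvalue on some weight space of $L(P)$. Its weight is $\mu$ by Lemma \ref{lemweight}. This proves the first inclusion in (\ref{incl}).

The second inclusion holds because $L(P)$ is a constituent of $M(P)$. The third is Corollary \ref{coreigen}: if the denominator of $m=PA_Q^{-1}$ divides $Q$, then its type is $\leq P$.

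Every eigenvalue on a finite-dimensional module occurs on one of its simple constituents. Hence (i) follows from (\ref{incl}) and Lemma \ref{leminj}.
\end{proof}

\begin{cor}\label{corstandard}
Let $u$ be regular and $P$ dominant.
\begin{enumerate}[(i)]
\item Suppose that any two roots of $P$ are equal or lie in different orbits. Then $\Sp_uM(P)_\mu=\Op_u(P)_\mu$.
\item Suppose that $\dot{\mathfrak g}$ is simply-laced. Then $\Sp_uM(P)_\mu=\bigsqcup_{P'\leq P}\Op_u(P')_\mu$.
\end{enumerate}
\end{cor}

\begin{proof}
In case (i), (F4) shows that there is no dominant monomial $P'<P$.

In case (ii), it suffices by (\ref{incl}) to show that $L(P')$ is a constituent of $M(P)$ for every dominant $P'\leq P$. Consider Nakajima's graded quiver varieties with framing $P$, which are indexed by the monomials $m\leq P$. By \cite[Theorem 14.3.2]{N1} and the multiplicity formula which accompanies it, $L(P')$ is a constituent as soon as the variety of $P'$ is non-empty.

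Let $m=P'A_Q\leq P$ be minimal among the monomials $\geq P'$ whose variety is non-empty, and suppose that $Q$ has a root. Choose a root $aq$, of colour $i$, whose exponent of $q$ is minimal in its orbit. Then $m_{i,a}>0$. At a point of the variety of $m$, this number is minus the Euler characteristic of the complex
\begin{equation*}
V_i(aq)\longrightarrow W_i(a)\oplus\bigoplus_{j\sim i}V_j(a)\longrightarrow V_i(aq^{-1}),
\end{equation*}
in the notation of \cite{N2}, placed in degrees $0,1,2$. The first map is injective by stability, and the middle cohomology is non-zero. Enlarging $V_i(aq)$ by one dimension inside the kernel of the second map gives a stable point for $mA_{i,aq}^{-1}$. This contradicts minimality, so $m=P'$.
\end{proof}

\begin{ex}
The first inclusion in (\ref{incl}) can be strict. Take $\mathfrak g=\slh$, $P=Y_{1,q^{-1}}Y_{1,q}$ and $Q=1-z/x$. The Bethe equation is
\begin{equation*}
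(1-x)\big(u_1(1-xq^2)(1-q^{-2})+(1-xq^{-2})(1-q^2)\big)=0.
\end{equation*}
The solution $x=1$ gives the monomial $m=1$, of type $1$. It corresponds to the trivial constituent of $M(P)$, and the other solution corresponds to $L(P)$. At the regular twist $u_1=-1$ the two solutions coincide, so an eigenvalue of type $1$ occurs on $L(P)$.
\end{ex}

\subsection{Completeness of the Bethe ansatz}

We return to the assumption $w_i\geq2\beta_i$.

\begin{prop}\label{propcomp}
Every irreducible component of $\Sigma(P,\beta)$ is the closure of $\phi_{P'}(\cX(P',\beta'))$, where $P'$ is a dominant monomial of $\chi_q(L(P))$ and $\wt P'-\beta'=\wt P-\beta$.
\end{prop}

\begin{proof}
Let $\Sigma_1$ be a component, and let $(u,S)$ be very general. A point of $\Sigma_1$ over $(u,S)$ is an eigenvalue on $M(PS)$. By Theorem \ref{theomain}, it is $e(u,m)$ for a monodromy-free monomial $m$ of type $\leq PS$. Since $S$ is separated from $P$, (F4) shows that this type is $P'S$, where $P'\leq P$ is dominant and has its roots in the orbits of those of $P$. The denominator $Q$ of $m$ has degree $\beta'\leq\beta$. By Proposition \ref{propdeform}, $(u,S,Q)\in\overline{\cX}(P',\beta')$.

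There are countably many possibilities for $P'$. For one of them, $\phi_{P'}^{-1}(\Sigma_1)\cap\overline{\cX}(P',\beta')$ has Zariski dense image in $\cB$. By Lemma \ref{lemdense}, $\phi_{P'}$ maps $\cX(P',\beta')$ to $\Sigma_1$, and its image is dense.

Finally, take a dilute triple $(0,S,Q)$ of $\cX(P',\beta')$ with $S$ separated from $P$. Its image lies in $\Sigma_1$, so $P'SA_Q^{-1}$ is a monomial of $L(P)\otimes M(S)$. By (F2), $P'$ is a monomial of $L(P)$.
\end{proof}

\begin{theo}\label{theocomplete}
Let $L(P)$ be a special module, for instance the trivial one, and let $w_i\geq2\beta_i$. For $(u,S)$ in a dense Zariski open subset $\cB^\circ\subset\cB$, the following holds on the weight space $E$ of depth $\beta$ of $L(P)\otimes M(S)$.
\begin{enumerate}[(i)]
\item The transfer matrices are simultaneously diagonalizable, with simple joint spectrum.
\item The map $Q\mapsto e(u,PSA_Q^{-1})$ is a bijection from the $PS$-admissible solutions of degree $\beta$ of the Bethe equations for $(u,PS)$ onto this spectrum.
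\end{enumerate}
In particular, there are exactly $\dim E$ such solutions.
\end{theo}

\begin{proof}
By Proposition \ref{propcomp}, $\Sigma(P,\beta)$ is irreducible. Over a dense open subset of $\cB$ it is a connected unramified covering, on which the multiplicity is constant. This multiplicity is 1 near the image of a dilute triple, by Proposition \ref{propbethe}. This proves (i).

The triples with $Q$ $PS$-admissible form a dense open subset of $\cX(P,\beta)$. Its image under $\phi_P$ contains a dense open subset of $\Sigma(P,\beta)$. The complement of the latter projects to a proper closed subset of $\cB$, which gives surjectivity in (ii). By Lemma \ref{leminj}, $\phi_P$ is injective over very general points of $\cB$. This is a constructible condition, so it holds over a dense open subset.
\end{proof}

The added sites can be sent to infinity. We then obtain a statement on $L(P)$ alone, with no restriction on the depth or on the spectral parameters.

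\begin{cor}\label{cormult}
Let $L(P)$ be special, let $u$ be regular, and let $\beta$ be arbitrary. Let $(u',S)$ tend to $(u,1)$ along a sequence in $\cB^\circ$. Pass to a subsequence along which the roots of all the solutions in Theorem \ref{theocomplete} converge in $\mathbb P^1$. Then exactly $\dim L(P)_{\wt P-\beta}$ of these solutions have all their limiting roots in $\C^\times$. As $Q$ runs over their limits, the $e(u,PA_Q^{-1})$ are the eigenvalues on $L(P)_{\wt P-\beta}$, each repeated according to its multiplicity.
\end{cor}

\begin{proof}
Listed with multiplicities, the eigenvalues over $(u',S)$ converge to those over $(u,1)$. By Lemma \ref{lemsigma}(ii), the latter are the eigenvalues on $L(P)$ in depth $\beta$, together with eigenvalues in smaller depths. By Lemma \ref{lemescape}(i), each solution converges coefficientwise to some $Q$, and its eigenvalue converges to $e(u,PA_Q^{-1})$. By Lemma \ref{lemweight}, this limit occurs on $L(P)$ only in depth $\deg Q$. Finally, $\deg Q=\beta$ if and only if no root tends to infinity.
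\end{proof}

\begin{rem}
\begin{enumerate}[(i)]
\item Kirillov--Reshetikhin modules are special \cite{He}, and the argument given there also applies to their tensor powers. A tensor product of special modules whose roots lie in disjoint sets of orbits is special. So Corollary \ref{cormult} applies to the homogeneous and to the generic inhomogeneous chains of Kirillov--Reshetikhin modules, in all untwisted types.
\item We do not claim that the limits in Corollary \ref{cormult} are admissible, even for a generic twist. They give monodromy-free monomials, which is the condition that replaces admissibility in Theorem \ref{theomain}.
\item For a simple module which is not special, Proposition \ref{propcomp} allows components other than the Bethe component. We do not know which dominant monomials of $\chi_q(L(P))$ give such components.
\end{enumerate}
\end{rem}

\end{document}
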